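\documentclass[12pt]{article}
\usepackage[a4paper,total={6.3in,8.9in}]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Mer}{\operatorname{Mer}}
\newcommand{\Cond}{\operatorname{Cond}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\bits}{\{0,1\}}

\title{Mergers with Optimal Seed Length from Algebraic Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A merger receives $M$ strings of $m$ bits. One of them is uniform, and the others may depend on it arbitrarily. Using a short seed, the merger must output a single $m$-bit string that is $\eps$-close to having min-entropy $(1-\delta)m$. The seed must have length at least $\log M-O(1)$, whereas the explicit merger of Dvir, Kopparty, Saraf and Sudan (FOCS '09) uses $\frac1\delta\log(2M/\eps)$ bits.

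We close this gap. For all constants $\delta,\eps>0$ we construct explicit strong mergers with seed length $\log M+O(1)$. As a consequence, we obtain strong extractors with optimal seed length for sources in which some unknown row has constant entropy rate. The same method gives condensers for arbitrary $n$-bit sources with seed length $\log n+O(1)$, which keep almost all the entropy and have output entropy rate close to one.

We build on the recent rank condensers of Cohen, Doron and Goldgraber. They bound the total rank loss of a subspace by the number of zeros of a determinant on a curve with many rational points. We show that an exponentially larger determinant bounds, in the same way, the collisions of an arbitrary source.
\end{abstract}

\tableofcontents

\section{Introduction}

Many constructions of randomness extractors first produce a list of candidate outputs, one of which is known to be random, and then combine the list without knowing which entry is the good one. The second step is performed by a \emph{merger}, an object introduced by Ta-Shma \cite{Ta96}. Mergers were used in the first extractors that are optimal up to constant factors \cite{LRVW03}, and in the first extractors with logarithmic seed and sublinear entropy loss \cite{DKSS13}. Their analysis is closely tied to the finite field Kakeya problem \cite{DS07,DW11}.

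Recently, Cohen, Doron and Goldgraber \cite{CDG26} used Parvaresh--Vardy codes on algebraic curves to construct subspace designs and rank condensers over every finite field. Their results concern linear and affine sources. In this paper we carry their determinant argument over to arbitrary sources, and use it to determine the seed length of explicit mergers up to an additive constant.

\paragraph{Mergers.}
A \emph{$k$-source} is a random variable of min-entropy at least $k$. We write $\dist_\kappa(Z)$ for the statistical distance from $Z$ to the nearest $\kappa$-source.

\begin{definition}[Merger]\label{def:merger}
A random variable $X=(X_1,\dots,X_M)$ is a \emph{somewhere-$k$-source} if it is a convex combination of random variables in each of which some row is a $k$-source. A map
\[
\Mer\colon(\bits^m)^M\times[D]\longrightarrow\bits^{m'}
\]
is a \emph{$(k\to_\eps\kappa)$-merger} if every somewhere-$k$-source $X$ satisfies
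\[
\E_{y\in[D]}\dist_\kappa\bigl(\Mer(X,y)\bigr)\le\eps .
\]
Its seed length is $\log D$. When $M=1$ we call it a \emph{$(k\to_\eps\kappa)$-condenser}.
\end{definition}

This is the strong form of the definition, since the output has to remain random when the seed is revealed. The classical setting is $k=m=m'$ and $\kappa=(1-\delta)m$. A map is \emph{explicit} if it can be evaluated deterministically in time polynomial in its input length.

The seed of a merger cannot be much shorter than the index of the good row. In the classical setting one needs $D=\Omega(M)$; see \cite{KN23} for the relation to lower bounds for condensers, and Proposition~\ref{prop:lower} for a direct proof. A random function attains $D=O(M)$ for constant $\delta$ and $\eps$.

Explicit constructions have approached this bound in stages. The linear mergers of \cite{LRVW03,Raz05,DS07,DR08} output a random linear combination of the rows, and have seed length $O(M)$. Dvir and Wigderson \cite{DW11} passed a curve through the rows and reduced the seed length to $O(\log(mM)/\delta)$. Dvir, Kopparty, Saraf and Sudan \cite{DKSS13} analyzed the same merger with multiplicities, and obtained $\frac1\delta\log(2M/\eps)$. For entropy rate $0.99$, this amounts to $M^{100}$ seeds. To our knowledge, no explicit merger with $O(M)$ seeds was known. Our main result provides one.

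\begin{theorem}[Optimal mergers]\label{thm:main}
For all $\delta,\eps\in(0,1/2]$ and $\beta\in(0,1]$ there are constants $C$ and $k_0$ such that the following holds. For all integers $M\ge1$ and $k_0\le k\le m$ with $k\ge\beta m$, there is an explicit $(k\to_\eps(1-\delta)k)$-merger
\[
\Mer\colon(\bits^m)^M\times[D]\longrightarrow\bits^{k},
\qquad D\le CM .
\]
In particular, for $k=m$ we obtain a classical merger with seed length $\log M+O(1)$.
\end{theorem}

We do not optimize $C$. If the output may be longer than a row, then no lower bound on $k$ is needed, and the dependence on $\delta$ and $\eps$ is polynomial.

\begin{theorem}\label{thm:core}
For all $\delta,\eps\in(0,1/2]$ and all integers $M\ge1$ and $1\le k\le m$, there is a $(k\to_\eps(1-\delta)k-1)$-merger for $M$ rows of length $m$ with
\[
D=O\!\left(\frac{M}{\delta^4\eps^2}\right),
\qquad
m'=O\!\left(m\log\frac1{\delta\eps}\right).
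\]
It does not depend on $k$, and can be evaluated in time $\mathrm{poly}(m,M,1/\delta,1/\eps)$.
\end{theorem}

\paragraph{Extracting mergers.}
A merger with $\kappa=m'$ has nearly uniform output, and is called \emph{extracting} \cite{KN23}. Zuckerman \cite{Zuc07} constructed extractors with $O(n)$ seeds for $n$-bit sources of constant entropy rate. We obtain the same number of seeds when only one of $M$ rows has constant rate, so that the overall rate may be as low as $\Theta(1/M)$.

\begin{theorem}\label{thm:extracting}
For all $\alpha,\eps\in(0,1/2]$ and $\beta\in(0,1]$ there are constants $C$ and $k_0$ such that, for all integers $M\ge1$ and $k_0\le k\le m$ with $k\ge\beta m$, there is an explicit $(k\to_\eps m')$-merger with output length $m'\ge(1-\alpha)k$ and $D\le CMm$.
\end{theorem}

Any such map has $D>M(m-k)$ (Proposition~\ref{prop:lower-extracting}). Hence the seed length is optimal up to an additive constant whenever $k/m$ is bounded away from $0$ and $1$.

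\paragraph{Condensers for arbitrary sources.}
The condensers of Guruswami, Umans and Vadhan \cite{GUV09} have constant output rate with seed length $(1+\alpha)\log(nk/\eps)+O(1)$, for any constant $\alpha>0$. For \emph{affine} sources, \cite{CDG26} achieves seed length $\log n+O(1)$. We achieve it for all sources.

\begin{theorem}\label{thm:condenser}
For all $\delta,\eps\in(0,1/2]$ there are constants $C$ and $k_0$ such that, for all integers $k_0\le k\le n$, there is an explicit $(k\to_\eps(1-\delta)k)$-condenser $\bits^n\times[D]\to\bits^k$ with $D\le Cn$.
\end{theorem}

Unlike Theorem~\ref{thm:main}, this result is not optimal for large $k$, since a random condenser needs only $O(n/k)$ seeds. We also do not obtain extractors for arbitrary sources with seed length $\log n+O(1)$ and output length $\Omega(k)$, which is an open problem in \cite[Chapter~6]{Vad12}. Corollary~\ref{cor:reduction} reduces that problem to the construction of a seedless object.

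\subsection{Proof technique}

\paragraph{The curve merger.}
Dvir and Wigderson view the rows as points $x_1,\dots,x_M\in\FF_q^s$. They interpolate a polynomial curve $f$ of degree less than $M$ through these points, and output its value at a random element of $\FF_q$. In the analysis of \cite{DKSS13}, each output symbol loses about $\log M$ of its $\log q$ bits. Entropy rate $1-\delta$ therefore requires $q\approx M^{1/\delta}$ seeds. If we insist on $q=O(M)$, each symbol has about $\log M$ bits but is guaranteed only $O(1)$ bits of entropy. The difficulty is that one parameter, $q$, is both the alphabet size and the number of seeds.

\paragraph{Passing to function fields.}
The same difficulty arises for rank condensers, and \cite{CDG26} resolves it by evaluating at the rational places of a function field over a fixed $\FF_q$. Their argument has three steps.
\begin{enumerate}
\item Prescribed residues are lifted to functions of low degree, using the Riemann--Roch theorem.
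\item A determinant in these functions is nonzero, because it is nonzero at the place where the residues were prescribed.
\item Each loss of rank at an evaluation place forces a zero of the determinant, and the number of zeros is bounded by the degree.
\end{enumerate}
We follow the same steps. For the first, we prescribe the $M$ rows as the values at $M$ rational places.

\paragraph{A determinant for arbitrary sources.}
Suppose that the good row is uniform on $\bits^s$ and determines the other rows. The source then consists of $K=2^s$ tuples of functions, each of degree $d=O(M)$. We form the $K\times K$ matrix that evaluates every multilinear monomial at every tuple. Its determinant $\Delta$ is nonzero at the place of the good row, and has degree at most $Ksd$.

Now suppose that, at a place $P$, most tuples collide with at least $2^{\delta s}$ others. The rows of the matrix that belong to colliding tuples have Taylor expansions around a common point. There are fewer than $2^{\delta s}/2$ monomials of degree below $cs$, where $c=c(\delta)>0$. Hence most rows must contribute a term of order at least $cs$, and $\Delta$ vanishes at $P$ to order $\Omega(cKs)$. Both $K$ and $s$ cancel, leaving only $O(d/c)$ such places. On the Garcia--Stichtenoth tower over a large enough constant field, this is a small fraction of the $O(M)$ available places.

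Forcing a determinant of monomials to vanish at clustered points is the method of Bombieri and Pila \cite{BP89}, in the local form due to Heath-Brown \cite{HB02}. It plays the role here that multiplicities play in \cite{DKSS13}.

\paragraph{Low entropy and high rate.}
The argument above loses $\delta s$ bits, which is too much when the good row has entropy $k\ll s$. However, the merger commutes with linear maps on the coordinates. We may therefore hash the rows down to $2k$ bits \emph{in the analysis}, with a hash function that depends on the source.

The output has constant entropy rate, but not rate close to one. We raise the rate with a constant number of additional seed bits. This step combines known somewhere-condensers \cite{BKSSW10,Zuc07} with the curve merger on a constant number of rows.

\section{Preliminaries}

Logarithms are to base $2$. For a random variable $Z$ with distribution $p$ on a finite set $\Omega$, and a real number $\kappa$, we use the formula
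\begin{equation}\label{eq:dist}
\dist_\kappa(Z)=\sum_{z\in\Omega}\max\{p(z)-2^{-\kappa},0\}
=\max_{T\subseteq\Omega}\bigl(p(T)-|T|2^{-\kappa}\bigr).
\end{equation}
When $2^\kappa\le|\Omega|$, this is the distance to the nearest $\kappa$-source.

\begin{fact}\label{fact:dist}
The following hold.
\begin{enumerate}
\item $\dist_\kappa(Z)$ is nondecreasing in $\kappa$, convex in the distribution of $Z$, and $1$-Lipschitz with respect to statistical distance.
\item $\dist_\kappa(Z)\le\dist_\kappa(\varphi(Z))$ for every function $\varphi$.
\item $\dist_{\kappa+\lambda}(U,V)\le\dist_\kappa(U)+\E_{u\sim U}\dist_\lambda(V\mid U=u)$.
\end{enumerate}
\end{fact}
\begin{proof}
The first item follows from the second expression in \eqref{eq:dist}. For the second item, note that $|\varphi(T)|\le|T|$ and $\Pr[\varphi(Z)\in\varphi(T)]\ge\Pr[Z\in T]$. For the third, use $1-\dist_\kappa(Z)=\sum_z\min\{p(z),2^{-\kappa}\}$ together with
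\[
\min\{p(u)p(v\mid u),2^{-\kappa-\lambda}\}\ge\min\{p(u),2^{-\kappa}\}\cdot\min\{p(v\mid u),2^{-\lambda}\}.\qedhere
\]
\end{proof}

By the first item, a $(k\to_\eps\kappa)$-merger followed by a $(\kappa\to_{\eps'}\kappa')$-condenser with an independent seed is a $(k\to_{\eps+\eps'}\kappa')$-merger.

For an integer $k$, call a somewhere-$k$-source \emph{elementary} if it is uniform on a set $S$ of size $2^k$ on which the map $x\mapsto x_j$ is injective for some $j$.

\begin{fact}\label{fact:elementary}
For an integer $k$, every somewhere-$k$-source is a convex combination of elementary ones.
\end{fact}
\begin{proof}
We may assume that $X_j$ is a $k$-source. Its distribution is a convex combination of uniform distributions on sets of size $2^k$. The conditional distribution of the other rows given $X_j$ is a convex combination of deterministic functions of $X_j$.
\end{proof}

We use two results on sources of constant entropy rate. Both hold for all sufficiently large $n$.

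\begin{theorem}[Somewhere-condensers \cite{BKSSW10,Zuc07}]\label{thm:somewhere}
For all $\beta,\gamma\in(0,1)$ there are constants $M_0$ and $\nu>0$, and an explicit map $\bits^n\to(\bits^{m_0})^{M_0}$ with $m_0\ge\nu n$, that sends every $\beta n$-source to a random variable that is $2^{-\Omega(n)}$-close to a somewhere-$(1-\gamma)m_0$-source.
\end{theorem}

\begin{theorem}[Linear-degree extractors \cite{Zuc07}]\label{thm:zuckerman}
For all $\alpha,\beta,\eps\in(0,1)$ there is an explicit $(\beta n\to_\eps m')$-condenser $\bits^n\times[D]\to\bits^{m'}$, that is, a strong extractor, with $m'\ge(1-\alpha)\beta n$ and $D=O(n)$.
\end{theorem}

\subsection{Function fields}

We refer to \cite{Sti09} for background. Let $F/\FF_q$ be a function field of genus $g$ with a rational place $P_\infty$. We write $v_P$ for the valuation at a place $P$, and $f(P)$ for the residue of $f$ at $P$. The space $\LL(dP_\infty)$ consists of the functions with no pole outside $P_\infty$, and a pole of order at most $d$ there. Since a nonzero function has as many zeros as poles,
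\begin{equation}\label{eq:zeros}
\sum_{P\ne P_\infty}v_P(f)\deg P\le d
\qquad\text{for all }0\ne f\in\LL(dP_\infty).
\end{equation}

\begin{lemma}[Lifting]\label{lem:lift}
Let $R_1,\dots,R_M$ be distinct places other than $P_\infty$, of total degree $e$, and let $d=e+2g-1$. The map $f\mapsto(f(R_1),\dots,f(R_M))$ from $\LL(dP_\infty)$ to the product of the residue fields has an $\FF_q$-linear right inverse $I$.
\end{lemma}
\begin{proof}
By the Riemann--Roch theorem, the domain has dimension $e+g$, and the kernel $\LL(dP_\infty-\sum_jR_j)$ has dimension $g$. So the image has dimension $e$, and the map is onto.
\end{proof}

\begin{theorem}[The Garcia--Stichtenoth tower \cite{GS96,SAKSD01}]\label{thm:gs}
Let $\ell\ge4$ be a prime power, let $q=\ell^2$, and let $u=\ell^i$ for an integer $i\ge1$. The $i$-th field of the Garcia--Stichtenoth tower over $\FF_q$ has genus $g\le u$, and $g\ge u/2$ if $i\ge2$. It has a rational place $P_\infty$ and a set of $(\ell-1)u$ other rational places. These places, a basis of $\LL(dP_\infty)$, and the values of the basis functions at these places can be computed in time $\mathrm{poly}(q,u,d)$.
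\end{theorem}

The next result is needed only for Theorem~\ref{thm:condenser}.

\begin{proposition}[{\cite[Proposition~3.7]{CDG26}}]\label{prop:place}
In the setting of Theorem~\ref{thm:gs}, suppose that $g\ge2$, and let $e$ be a prime with $2g-1<e\le2(2g-1)$. A place $Q$ of degree $e$, together with its residue field and residue map, can be computed deterministically in time $\mathrm{poly}(q,g)$.
\end{proposition}

\section{Algebraic-Geometric Mergers}

\subsection{Construction framework}

Let $F/\FF_q$ be a function field of genus $g$ with a rational place $P_\infty$. Let $R_1,\dots,R_M$ be distinct rational places, and let $\PP$ be a set of $D$ rational places, all different from $P_\infty$. The set $\PP$ may contain some of the $R_j$. Set
\[
d=M+2g-1,
\]
and let $I\colon\FF_q^M\to\LL(dP_\infty)$ be the map of Lemma~\ref{lem:lift}.

\begin{definition}[AG merger]\label{def:ag}
For $x=(x_1,\dots,x_M)\in(\FF_q^s)^M$, define $f^x\in\LL(dP_\infty)^s$ by
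\[
f^x_i=I(x_{1,i},\dots,x_{M,i})\qquad(1\le i\le s).
\]
For $P\in\PP$, let $\Mer_s(x,P)=f^x(P)\in\FF_q^s$.
\end{definition}

By construction, $f^x(R_j)=x_j$ for every $j$. When $F$ is the rational function field, this is the curve merger of \cite{DW11}.

\subsection{The merger property}

We first bound the collisions in a general family of function tuples. Fix integers $h\ge2$ and $s,t\ge1$. Let
\[
B=\{0,\dots,h-1\}^s,
\qquad
\mu=\mu(h,s,t)=\bigl|\{b\in B:|b|<t\}\bigr|,
\]
where $|b|=\sum_ib_i$. For $f\in F^s$ and $a\in B$, write $f^a=\prod_if_i^{a_i}$.

\begin{definition}[Free family]
A family $(f^x)_{x\in S}$ in $\LL(dP_\infty)^s$ is \emph{$h$-free} if there is a set $A\subseteq B$ with $|A|=|S|$ such that
\[
\Delta=\det\bigl((f^x)^a\bigr)_{x\in S,\,a\in A}\ne0 .
\]
\end{definition}

The following lemma takes the place of the bound on kernel dimension by determinant valuation in \cite{CDG26}.

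\begin{lemma}[Collisions and determinant valuation]\label{lem:valuation}
Let $(f^x)_{x\in S}$ be $h$-free, with determinant $\Delta$, and let $P\in\PP$. For $z\in\FF_q^s$, let $S_z=\{x\in S:f^x(P)=z\}$. Then
\[
v_P(\Delta)\ge t\sum_z\max\{|S_z|-\mu,0\}.
\]
\end{lemma}
\begin{proof}
For $x\in S$, let $z(x)=f^x(P)$ and write $f^x=z(x)+w^x$. Every coordinate of $w^x$ vanishes at $P$. By the binomial theorem, the row of the matrix indexed by $x$ equals
\[
\sum_{b\in B}(w^x)^b\,c_{z(x),b}.
\]
Here $c_{z,b}\in\FF_q^A$ depends only on $z$ and $b$. Its entry at $a$ is $\prod_i\binom{a_i}{b_i}z_i^{a_i-b_i}$ if $b\le a$ coordinatewise, and is zero otherwise. Since the determinant is multilinear in the rows,
\[
\Delta=\sum_{(b_x)\in B^S}\Bigl(\prod_{x\in S}(w^x)^{b_x}\Bigr)\det\bigl(c_{z(x),b_x}\bigr)_{x\in S}.
\]
If two elements of the same set $S_z$ receive the same vector $b$, then the last determinant has two equal rows. Thus, in every nonzero term, at most $\mu$ elements of each $S_z$ have $|b_x|<t$. Such a term has valuation at least $\sum_x|b_x|\ge t\sum_z\max\{|S_z|-\mu,0\}$.
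\end{proof}

\begin{proposition}[Collision bound]\label{prop:collision}
Let $(f^x)_{x\in S}$ be an $h$-free family in $\LL(dP_\infty)^s$, and let $X$ be uniform on $S$. For $\kappa=\log|S|-\log(2\mu)$ we have
\[
\E_{P\in\PP}\dist_\kappa\bigl(f^X(P)\bigr)\le\frac{2(h-1)sd}{tD}.
\]
\end{proposition}
\begin{proof}
Fix $P\in\PP$. A value $z$ contributes to \eqref{eq:dist} only if $|S_z|>2\mu$, and in that case $|S_z|\le2(|S_z|-\mu)$. By Lemma~\ref{lem:valuation},
\[
\dist_\kappa\bigl(f^X(P)\bigr)\le\sum_{z:\,|S_z|>2\mu}\frac{|S_z|}{|S|}\le\frac{2\,v_P(\Delta)}{t\,|S|}.
\]
Every entry of the matrix lies in $\LL((h-1)sd\,P_\infty)$, so $0\ne\Delta\in\LL(|S|(h-1)sd\,P_\infty)$. By \eqref{eq:zeros}, we have $\sum_{P\in\PP}v_P(\Delta)\le|S|(h-1)sd$. Averaging over $P$ proves the claim.
\end{proof}

We now apply this to the merger, with the rows restricted to a subalphabet.

\begin{proposition}\label{prop:merger}
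Let $H\subseteq\FF_q$ have size $h$, let $k$ be an integer, and let $X$ be a somewhere-$k$-source with rows in $H^s$. Then
\[
\E_{P\in\PP}\dist_{k-\log(2\mu)}\bigl(\Mer_s(X,P)\bigr)\le\frac{2(h-1)sd}{tD}.
\]
\end{proposition}
\begin{proof}
By Facts~\ref{fact:dist} and~\ref{fact:elementary}, we may assume that $X$ is uniform on a set $S$ of size $2^k$ on which $x\mapsto x_j$ is injective. The monomials with exponents in $B$ span all functions from $H^s$ to $\FF_q$. Hence there is a set $A\subseteq B$ of size $|S|$ for which the matrix $(x_j^{\,a})_{x\in S,a\in A}$ is invertible. This matrix is the residue of $((f^x)^a)_{x\in S,a\in A}$ at $R_j$. The family $(f^x)_{x\in S}$ is therefore $h$-free, and Proposition~\ref{prop:collision} applies.
\end{proof}

For binary rows, the length of the rows does not matter.

\begin{proposition}\label{prop:hash}
Let $q$ be even, let $k\ge1$ be an integer, and let $X$ be a somewhere-$k$-source with rows in $\FF_2^m\subseteq\FF_q^m$. For every $t\ge1$, setting $\mu=\mu(2,2k,t)$,
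\[
\E_{P\in\PP}\dist_{k-\log(2\mu)}\bigl(\Mer_m(X,P)\bigr)\le\frac{4kd}{tD}.
\]
\end{proposition}
\begin{proof}
Again we may assume that $X$ is elementary, with good row $j$. A uniformly random matrix in $\FF_2^{2k\times m}$ identifies two given distinct vectors with probability $2^{-2k}$. The support of $X_j$ contains fewer than $2^{2k}$ pairs, so some matrix $\pi\in\FF_2^{2k\times m}$ is injective on it. Hence $\pi X=(\pi X_1,\dots,\pi X_M)$ is a somewhere-$k$-source with rows in $\FF_2^{2k}$.

View $\pi$ as a matrix over $\FF_q$. The merger applies the same linear map in every coordinate, so
\[
\pi\,\Mer_m(x,P)=\Mer_{2k}(\pi x,P).
\]
By Fact~\ref{fact:dist}(2), it suffices to prove the bound for $\Mer_{2k}(\pi X,P)$. This is Proposition~\ref{prop:merger} with $H=\FF_2$ and $s=2k$.
\end{proof}

\subsection{Instantiating with the Garcia--Stichtenoth tower}\label{sec:instantiate}

Given $\delta,\eps\in(0,1/2]$, set
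\begin{equation}\label{eq:params}
c=\frac{\delta^2}{16},
\qquad
\ell=\text{the least power of two that is at least }\frac{24}{c\,\eps},
\qquad
q=\ell^2 .
\end{equation}
The binary entropy function satisfies $H_2(c)\le2\sqrt c=\delta/2$. Therefore, for every $s\ge1$, the choice $t=\lfloor cs\rfloor+1$ gives
\begin{equation}\label{eq:mu}
t>cs,
\qquad
\mu(2,s,t)=\sum_{i\le cs}\binom si\le2^{\delta s/2}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
Let $u=\ell^i$ be the least power with $i\ge1$ and $u\ge M$, so that $u\le\ell M$. Let $F$ be the corresponding field of Theorem~\ref{thm:gs}. From its $(\ell-1)u$ listed places, choose $R_1,\dots,R_M$ and a set $\PP$ of size $D=\ell u/2$. Then $d=M+2g-1<3u$. Our merger is $\Mer_m$, restricted to binary rows.

Apply Proposition~\ref{prop:hash} with $t=\lfloor2ck\rfloor+1$. By \eqref{eq:mu}, we have $k-\log(2\mu)\ge(1-\delta)k-1$, and the error is at most
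\[
\frac{4kd}{tD}\le\frac{2d}{cD}\le\frac{12}{c\ell}\le\eps .
\]
The number of seeds is $D\le\ell^2M=O(M/(\delta^4\eps^2))$, and the output has $2m\log\ell$ bits. The places and evaluations are supplied by Theorem~\ref{thm:gs}, and $I$ is computed from them by linear algebra.
\end{proof}

\section{Restoring the Entropy Rate}

The merger of the preceding section keeps almost all the entropy, but lengthens the row by a constant factor. In this section we remove this factor with a constant number of seed bits. We then derive the remaining theorems and the lower bounds.

\subsection{Condensing with a constant seed}

Condensers of the following kind go back to \cite{Raz05,Zuc07,DR08}. We give a proof of the form that we need.

\begin{lemma}\label{lem:rate}
For all $\beta\in(0,1)$ and $\gamma\in(0,1/4]$ there is $\nu\in(0,1]$ such that the following holds for every $\eps\in(0,1/2]$ and all sufficiently large $n$. There is an explicit $(\beta n\to_\eps(1-\gamma)w)$-condenser $\bits^n\times[D]\to\bits^w$ with $\nu n\le w\le2\beta n$, where $D$ depends only on $\beta,\gamma,\eps$.
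\end{lemma}
\begin{proof}
Apply Theorem~\ref{thm:somewhere} with $\gamma/2$ in place of $\gamma$. It produces $M_0$ rows of length $m_0\ge\nu n$. For large $n$, they are $\eps/2$-close to a somewhere-$k$-source, where $k=\lfloor(1-\gamma/2)m_0\rfloor$.

Choose integers $b$ and $a$ with $2^b\ge4M_0/\eps$ and $a\ge2(b+3)/\gamma$. Let $q=2^{a+b}$, fix a set $H\subseteq\FF_q$ of size $h=2^a$, and encode each row injectively in $H^s$, where $s=\lceil m_0/a\rceil$. Apply Definition~\ref{def:ag} over the rational function field, with $d=M_0-1$ and $D=q$. The output length is $w=(a+b)s\ge\nu n$.

Use Proposition~\ref{prop:merger} with $t=s$. The error is at most $2hM_0/q\le\eps/2$. Since $\mu\le\binom{2s-1}{s}\le2^{2s-1}$, the output entropy is at least $k-2s$. From $m_0\ge a(s-1)$ we get
\[
k-2s-(1-\gamma)w\ge\Bigl(\frac{\gamma a}2-b-2\Bigr)s-a-1\ge s-a-1,
\]
which is nonnegative for large $n$.

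It remains to bound $w$ from above. A source that is uniform on $2^{\lceil\beta n\rceil}$ points has at most $2^{\beta n+1}$ outputs for each seed. As $\eps\le1/2$, equation~\eqref{eq:dist} gives $(1-\gamma)w\le\beta n+2$. Hence $w\le2\beta n$ for large $n$.
\end{proof}

We recover almost all the entropy by repetition, as in \cite{WZ99}.

\begin{proposition}\label{prop:repack}
For every integer $L\ge1$ and all $\delta,\eps\in(0,1/2]$ there is a constant $D$ such that, for all sufficiently large integers $k$, there is an explicit $((1-\delta/4)k\to_\eps(1-\delta)k)$-condenser $\bits^{Lk}\times[D]\to\bits^k$.
\end{proposition}
\begin{proof}
Let $n=Lk$, $\beta=\delta/(16L)$ and $\gamma=\delta/4$. Let $\nu$ be given by Lemma~\ref{lem:rate}, and let $\Cond$ be the condenser of that lemma with error $\eps'=\eps\nu/2$. It requires entropy $\delta k/16$, and its output length satisfies $\nu k\le w\le\delta k/8$. Set $r=\lfloor(1-\delta/2)k/w\rfloor$, so that $r\le1/\nu$. With independent seeds $y_1,\dots,y_r$, we output
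\[
\bigl(\Cond(x,y_1),\dots,\Cond(x,y_r)\bigr),
\]
padded with zeros to $k$ bits.

Let $X$ be a $(1-\delta/4)k$-source. Fix $y_1,\dots,y_{i-1}$, and let $U$ consist of the first $i-1$ blocks of the output. It has at most $(1-\delta/2)k$ bits. Thus, except with probability $\eps'$ over $u\sim U$, the source $(X\mid U=u)$ has min-entropy at least $\delta k/4-\log(1/\eps')$. This is at least $\delta k/16$ for large $k$, and so
\[
\E_{y_i}\ \E_{u\sim U}\dist_{(1-\gamma)w}\bigl(\Cond(X,y_i)\mid U=u\bigr)\le2\eps' .
\]
By Fact~\ref{fact:dist}(3) and induction on $i$, the output has entropy $(1-\gamma)rw$ with error at most $2r\eps'\le\eps$. Finally,
\[
(1-\gamma)rw\ge\Bigl(1-\frac\delta4\Bigr)\Bigl(1-\frac\delta2-\frac\delta8\Bigr)k\ge(1-\delta)k .\qedhere
\]
\end{proof}

\subsection{Mergers and extracting mergers}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:core} with parameters $\delta/8$ and $\eps/2$. It uses $O(M)$ seeds, and for $k\ge8/\delta$ its output entropy is at least $(1-\delta/4)k$. Since $m\le k/\beta$, the output can be padded to length $Lk$, for an integer $L$ that depends only on $\beta,\delta,\eps$. Now apply Proposition~\ref{prop:repack} with error $\eps/2$.
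\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:extracting}]
Apply Theorem~\ref{thm:main} with parameters $\alpha/2$ and $\eps/2$. Its output has length $k$ and entropy $(1-\alpha/2)k$. Then apply Theorem~\ref{thm:zuckerman} with loss parameter $\alpha/2$ and error $\eps/2$. The final output has at least $(1-\alpha/2)^2k\ge(1-\alpha)k$ bits, and the number of seeds is $O(M)\cdot O(k)$.
\end{proof}

Composing Theorem~\ref{thm:extracting} with a seedless map gives the reduction mentioned in the introduction.

\begin{corollary}\label{cor:reduction}
Fix a constant $\eps\in(0,1/4]$. Suppose that an explicit map sends every $k$-source on $n$ bits to $O(n/k)$ rows of length $O(k)$ that are $\eps$-close to a somewhere-$\Omega(k)$-source. Then, for $k$ larger than a constant, there is an explicit strong extractor for $k$-sources with error $2\eps$, output length $\Omega(k)$ and seed length $\log n+O(1)$.
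\end{corollary}

\subsection{Condensers for arbitrary sources}

For a general source there is no good row to certify that the determinant is nonzero. We use instead a place of large degree, and the algebraic-geometric Parvaresh--Vardy encoding of \cite{PV05,GP08,CDG26}. The Moore determinant of \cite{CDG26} is replaced by a Vandermonde determinant.

\begin{proposition}\label{prop:pv}
Let $\delta,\eps\in(0,1/2]$, and let $\ell$ be as in \eqref{eq:params}. For all integers $1\le k\le n$ there is a $(k\to_\eps(1-\delta)k-1)$-condenser on $n$ bits with at most $\ell^3n$ seeds and output length $2k\log\ell$. It can be evaluated in time $\mathrm{poly}(n,\ell)$.
\end{proposition}
\begin{proof}
Let $u=\ell^i$ be the least power with $i\ge2$ and $u\ge2n$, so that $u\le\ell^2n$. The corresponding field of Theorem~\ref{thm:gs} has genus $g$ with $\max\{n,2\}\le g\le u$. By Bertrand's postulate and Proposition~\ref{prop:place}, we can compute a place $Q$ of degree $e$, where $n\le e<4g$. Identify $\bits^n$ with a subset of the residue field of $Q$.

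Let $d=e+2g-1<6u$, and let $I$ be the map of Lemma~\ref{lem:lift} for the single place $Q$. Let $\PP$ consist of $D=\ell u/2$ of the listed rational places, and define
\[
f^x=\bigl(I(x),I(x^2),I(x^4),\dots,I(x^{2^{k-1}})\bigr),
\qquad
\Cond(x,P)=f^x(P).
\]

It suffices to consider a source that is uniform on a set $S$ of size $2^k$. For $a\in\bits^k$, the residue of $(f^x)^a$ at $Q$ is $x^{\sum_ia_i2^{i-1}}$. As $a$ varies, the exponent runs through $0,\dots,2^k-1$. Hence the residue of the matrix $((f^x)^a)_{x\in S,a\in\bits^k}$ is a Vandermonde matrix with distinct nodes, and the family is $2$-free.

Apply Proposition~\ref{prop:collision} with $s=k$ and $t=\lfloor ck\rfloor+1$. By \eqref{eq:mu}, the output entropy is at least $(1-\delta)k-1$, and the error is at most $2d/(cD)\le24/(c\ell)\le\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:condenser}]
Apply Proposition~\ref{prop:pv} with parameters $\delta/8$ and $\eps/2$, followed by Proposition~\ref{prop:repack} with $L=2\log\ell$ and error $\eps/2$.
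\end{proof}

\subsection{Lower bounds}

We include short proofs that the seed lengths in Theorems~\ref{thm:main} and~\ref{thm:extracting} are optimal. We make no claim of novelty for these bounds; related ones appear in \cite{KN23}.

\begin{proposition}\label{prop:lower}
Let $\Mer\colon(\bits^m)^M\times[D]\to\bits^{m'}$ be an $(m\to_{1/2}\kappa)$-merger with $\kappa\ge10$. Then $D\ge M\kappa/(8m')$.
\end{proposition}
\begin{proof}
Call $\chi(x)=(\Mer(x,y))_{y\in[D]}$ the color of $x$. Let $X$ be uniform on $(\bits^m)^M$. Its rows are independent, so the mutual informations between the rows and $\chi(X)$ sum to at most $Dm'$. Fix a row $j$ for which this information is at most $\lambda=Dm'/M$.

For $r\in\bits^m$, let $p_r$ be the probability that $\chi(X)$ equals the color of some $x$ with $x_j=r$. The relative entropy of $(\chi(X)\mid X_j=r)$ with respect to $\chi(X)$ is at least $\log(1/p_r)$. Hence $\E_r\log(1/p_r)\le\lambda$. By Markov's inequality, $p_r\ge2^{-4\lambda}$ for at least $3/4$ of the strings $r$.

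Draw $K=\lceil2^{4\lambda+1}\rceil$ independent samples of $\chi(X)$. Say that $r$ is covered if some $x$ with $x_j=r$ has one of the sampled colors. The expected fraction of covered strings is at least $\frac34(1-e^{-2})>0.64$, so we may fix samples that cover this many.

Consider the source whose $j$-th row is uniform, and whose other rows are chosen to give a sampled color whenever this is possible. For every seed, its output lies in a set of size $K$ with probability at least $0.64$. By \eqref{eq:dist}, we have $0.64-K2^{-\kappa}\le1/2$. Since $K\le3\cdot2^{4\lambda}$, this gives $4\lambda\ge\kappa-5\ge\kappa/2$.
\end{proof}

A somewhere-$m$-source is also a somewhere-$k$-source. Thus, when $k\ge20$, a merger with the guarantee of Theorem~\ref{thm:main} must have $D\ge M/16$.

\begin{proposition}\label{prop:lower-extracting}
Let $\eps<1/2$ and $m'\ge1$. Every $(k\to_\eps m')$-merger $(\bits^m)^M\times[D]\to\bits^{m'}$ has $D>M(m-k)$.
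\end{proposition}
\begin{proof}
There is a set of at least $2^{Mm-D}$ inputs on which the first output bit depends only on the seed. Its projection to some row has size at least $2^{m-D/M}$, so it supports a somewhere-$(m-D/M)$-source. For every seed, the output on this source is $1/2$-far from uniform. Hence $m-D/M<k$.
\end{proof}

\paragraph{Comparison with previous results.}
Table~\ref{tab:comparison} lists the explicit mergers discussed in the introduction. For constant $\delta$ and $\eps$, Theorem~\ref{thm:main} reduces the number of seeds from $M^{1/\delta}$ to $O(M)$. The bound of \cite{DKSS13} has an explicit dependence on $\delta$ and $\eps$, whereas the additive constant in Theorem~\ref{thm:main} is inherited from Theorem~\ref{thm:somewhere}. We therefore claim an improvement for classical mergers only when $\delta$ and $\eps$ are constant.

\begin{table}[ht]
\centering
\caption{Mergers for $M$ rows of $m$ bits, with output length $m$, output entropy $(1-\delta)m$ and error $\eps$, where $\delta$ and $\eps$ are constants.}
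\label{tab:comparison}
\medskip
\begin{tabular}{@{}ll@{}}
\toprule
Reference & Seed length\\
\midrule
Linear mergers \cite{LRVW03,Raz05,DS07,DR08} & $O(M)$\\
\cite{DW11} & $O(\log(mM))$\\
\cite{DKSS13} & $\frac1\delta\log M+O(1)$\\
\midrule
Theorem~\ref{thm:main} & $\log M+O(1)$\\
Lower bound (Proposition~\ref{prop:lower}) & $\log M-O(1)$\\
\bottomrule
\end{tabular}
\end{table}

\end{document}
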